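\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]

\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cD{{\mathcal D}}
\def\cL{{\mathcal L}}
\def\fp{{\mathfrak p}}
\def\fP{{\mathfrak P}}
\def\fq{{\mathfrak q}}
\def\fQ{{\mathfrak Q}}
\def\fc{{\mathfrak c}}
\def\fm{{\mathfrak m}}
\def\bN{{\mathbf N}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Eis}{Eis}
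\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}

\begin{document}
\title[Independence of central $L$-values]{Refined class number formulae and the
algebraic independence of central $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A_1,\dots,A_m$ be pairwise non-isogenous simple abelian varieties over $\Q$,
of any dimensions, with potential complex multiplication. We prove that the values
$L(A_j,\chi,1)$ are algebraically independent functions of the Dirichlet character
$\chi$, and so are their absolute values. It follows that these values determine
such a variety up to isogeny. The proof factors a refined class number formula for
Hecke characters.
\end{abstract}
\maketitle

\section{Introduction}\label{s:intro}

This paper carries a method of Gross and Tan from function fields over to Hecke
characters of number fields, and applies it to complex $L$-functions of arbitrary
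degree. The main result is Theorem \ref{t:main}. For abelian varieties it takes the
form of Theorem \ref{t:av} below.

We begin by recalling the method. For an abelian extension of a global function
field, the refined class number formula proposed by Gross \cite{gr} gives the first
term of the Stickelberger element in the augmentation filtration. This term is a
class number times a determinant of norm residue symbols of units. Tan \cite{tan}
noticed that, for a tower of abelian extensions, the two sides of the formula split
into factors indexed by characters, and that the factors of the determinant are
generic once the top field is large. By comparing factors he obtained the $p$-parts
of conjectures of Rubin and Burns. These conjectures are now theorems over function
fields \cite{bu}. The comparison also shows that the Stickelberger element of each
single character has exactly the expected order. We prove a statement of this kind
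over number fields, in a setting where the Stickelberger elements interpolate
central $L$-values.

An abelian variety $A/\Q$ is said to have \emph{potential complex multiplication}
if $\mathrm{End}(A_{\bar\Q})\otimes\Q$ contains a commutative semisimple algebra of
degree $2\dim A$. Examples are the Jacobians of Fermat curves and the Weil
restriction of any CM abelian variety over any number field. For a Dirichlet
character $\chi$ the twisted $L$-function $L(A,\chi,s)$ is meromorphic on $\C$, and
its central point is $s=1$.

\begin{theorem}\label{t:av}
Let $A_1,\dots,A_m$ be pairwise non-isogenous $\Q$-simple abelian varieties over
$\Q$ with potential complex multiplication. Let $P\in\C[X_1,\dots,X_m]$ be
non-zero, and let $B>0$. Then, as $X\to\infty$, there are $\gg X(\log X)^B$
primitive Dirichlet characters $\chi$ of conductor at most $X$ such that every
$L(A_j,\chi,s)$ is holomorphic and non-zero at $s=1$ and
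$$P\bigl(L(A_1,\chi,1),\dots,L(A_m,\chi,1)\bigr)\neq0 .$$
The same is true with $|L(A_j,\chi,1)|$ in place of $L(A_j,\chi,1)$.
\end{theorem}

Thus the vectors of twisted central values are Zariski dense in $\C^m$. Binomials
$P$ give an isogeny criterion.

\begin{corollary}\label{c:isog}
Let $A,A'$ be abelian varieties over $\Q$ with potential complex multiplication,
and let $c>0$. If $|L(A,\chi,1)|=c\,|L(A',\chi,1)|$ for all but finitely many of
the primitive $\chi$ for which both sides are finite and non-zero, then $A$ and
$A'$ are isogenous over $\Q$.
\end{corollary}

Let us compare this with earlier work. By analytic methods, the existence of
non-vanishing Dirichlet twists at the central point is known for cusp forms over
$\Q$ of degree at most four (Rohrlich \cite{ro}, Luo \cite{luo}, Radziwi{\l}{\l}
and Yang \cite{ry}). Determination by twisted central values was proved by Luo and
Ramakrishnan \cite{lr} in degree two and by Munshi and Sengupta \cite{ms} in degree
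three. In higher degree, Dimitrov, Januszewski and Raghuram \cite{djr} obtain
non-vanishing from congruences with a second critical value, which an abelian
variety does not have. For Hecke characters of CM fields there are strong results
on anticyclotomic twists \cite{hs,bhty}, but those twists do not come from $\Q$.
The closest work is that of Kriz and Nordentoft \cite{kn} on horizontal $p$-adic
$L$-functions; see also \cite{fn}. They prove simultaneous non-vanishing for
several elliptic curves by propagating a known non-zero value, and they also use
Kurihara's conjecture as a source of such a value. In Theorem \ref{t:av} the degree
is unrestricted, no initial non-vanishing is assumed, and every polynomial relation
is excluded. The characters we produce have large order. We prove nothing about
quadratic twists or about a prescribed cyclotomic tower.

The proof runs as follows. We choose an auxiliary prime $p$. To a Hecke character
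and a tamely ramified abelian $p$-extension with group $H$ we attach a
Stickelberger element $\theta$ in the group ring of $H$. It is built from an
$S$-unit equivariant form of the Eisenstein--Kronecker class of Kings and Sprang
\cite{ks}. When the Hecke character is congruent to $1$, the element $\theta$
satisfies a formula of Gross type modulo $p$ (Theorem \ref{t:cnf}). Tan's
factorization transfers this to other characters, provided that the factors of the
regulator are non-zero. Over function fields that comes from the local Leopoldt
theorem. Here we arrange it with the Chebotarev theorem, and we can do so for
extensions coming from $\Q$. The order of $\theta$ is then equal to its number of
trivial zeros (Theorem \ref{t:order}). This number can be varied by choosing the
Frobenius classes of the ramified primes. We choose them so that the monomials of
$P$ give elements of pairwise different orders, and such elements cannot cancel.

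\section{Admissible data and augmentation quotients}\label{s:adm}

In this section we fix the notation.

\subsection{Admissible data}
A \emph{CM type} of a number field $E$ is a set $\Sigma$ of embeddings $E\to\C$
lifted from a CM type of a CM subfield. Put $g=|\Sigma|=[E:\Q]/2$ and
$N(a)=\prod_{\sigma\in\Sigma}\sigma(a)$. The absolute norm of an ideal is written
$\bN$. A Hecke character $\psi$ is \emph{of type $\Sigma$} if
$\psi((a))=N(a)^{-1}$ for all $a$ congruent to $1$ modulo its conductor. The
primitive $L$-function $L(\psi,s)$ is entire, and its central point is $s=0$.

Let $p$ be an odd prime, and fix an isomorphism $\C\simeq\C_p$. We write $\val$ for
the valuation with $\val(p)=1$, and $\cO$, $\fm$, $\F$ for its ring of integers,
maximal ideal and residue field. The Teichm\"uller character is
$\omega:\F_p^*\to\cO^*$.

\begin{definition}\label{d:adm}
The data $(E,\Sigma,\psi,S,\rho)$ are \emph{admissible} if the following hold.
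\begin{enumerate}
\item The sets $\Sigma_p$, $\bar\Sigma_p$ of primes over $p$ induced by $\Sigma$
and by its complement are disjoint. The primes in $\bar\Sigma_p$ are unramified
over $\Q$. Each $\fp\in\Sigma_p$ has residue field $\F_p$, and
$\mu_p\not\subset E_\fp$.
\item $S$ is a finite set of at least two finite places, none over $p$, and
$\Pic(\cO_{E,S})=0$.
\item $\psi$ is of type $\Sigma$, unramified outside $S\cup\Sigma_p$, and at most
tamely ramified at $\Sigma_p$.
\item $\rho:G_E\to H$ is a homomorphism to a finite abelian $p$-group, unramified
outside $S$.
\end{enumerate}
\end{definition}

Put $U=\cO_{E,S}^*$, $E_S=\prod_{v\in S}E_v$ and
$\cO_\Sigma=\prod_{\fp\in\Sigma_p}\cO_\fp$. On $\cO_\Sigma$ the map $N$ is the norm
to $\Z_p$. The torsion subgroup of $U$ has order prime to $p$. We fix a complement
$U'$ of it, which is free of rank $g+|S|-1$.

Let $(a)^S$ be the prime-to-$S$ part of the ideal $(a)$. The idelic forms of $\psi$
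and $\rho$ give locally constant characters $\psi_S=\prod\psi_v$ and
$\rho_S=\prod\rho_v$ of $E_S^*$, and a character
$\varepsilon=\prod\varepsilon_\fp$ of $\cO_\Sigma^*$, such that
\begin{equation}\label{e:idelic}
\psi((a)^S)=\psi_S(a)N(a)^{-1}\varepsilon(a)^{-1},\qquad \rho((a)^S)=\rho_S(a)
\end{equation}
for all $a\in E^*$ prime to those $\fp$ with $\varepsilon_\fp\ne1$. We write
$\varepsilon_\fp=\omega^{-b_\fp}$ with $0\le b_\fp<p-1$. On $U$ we have
$\psi_S=N\varepsilon$ and $\rho_S=1$. In particular $\psi_S$ has values in $\cO^*$.
Reduction of $\psi$ modulo $\fm$ gives a Galois character $\bar\psi:G_E\to\F^*$,
unramified outside $S\cup\Sigma_p$. Its local components are the reductions of
$\psi_S$ and of $(N\varepsilon)^{-1}$.

\subsection{Group rings and augmentation ideals}
Let $I$ be the augmentation ideal of $\F[H]$. The \emph{order} $\ord\xi$ of
$\xi\in\cO[H]$ is the supremum of those $d$ for which the reduction of $\xi$ lies
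in $I^d$. The units of $\cO[H]$ are the elements of order $0$.

Suppose that $H$ is free over $\Z/p^n$ with basis $h_0,\dots,h_l$, and put
$x_j=h_j-1$. Then $\F[H]=\F[x_0,\dots,x_l]/(x_0^{p^n},\dots,x_l^{p^n})$. An element
$\xi$ of order $d<p^n$ has an \emph{initial form} $[\xi]$, which is a non-zero
homogeneous polynomial of degree $d$. We always have
$\ord\xi\xi'\ge\ord\xi+\ord\xi'$. If the right side is less than $p^n$, then
equality holds and $[\xi\xi']=[\xi][\xi']$. We write $\bar\rho$ for the composite
of $\rho$ with $H\to I/I^2$. Its values are linear forms in the $x_j$.

\section{Stickelberger elements of Hecke characters}\label{s:stick}

In this section and the next, the data $(E,\Sigma,\psi,S,\rho)$ are admissible. The
class constructed below is the weight one class of Kings and Sprang \cite{ks}. We
give the construction because we need equivariance under $U$ and the relation
(\ref{e:boundary}).

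\subsection{The Eisenstein class}
Let $R\subset\cO$ be the ring of integers of a sufficiently large finite extension
of the completion of $\Q_p^{\rm ur}$. By the theory of complex multiplication there
is an abelian scheme $A/R$ with $\cO_E$-action and $A(\C)=\C^\Sigma/\cO_E$. By
Definition \ref{d:adm}(1) its formal group $\hat A$ is a formal torus whose
character group $T$ is free of rank one over $\cO_\Sigma$. We identify $T$ with
$\cO_\Sigma$. The ring of functions on $\hat A$ is the ring $\Lambda=R[[T]]$ of
measures on $T$. Let $t_1,\dots,t_g\in\Lambda$ be a $\Z_p$-basis of $T$, and put
$$\varpi=d\log t_1\wedge\dots\wedge d\log t_g,\qquad M=\Lambda\varpi .$$
The period $\Omega_E\in\C^*$ is defined by
$dz_1\wedge\dots\wedge dz_g=\Omega_E\varpi$. The group $U$ acts on $M$ by
pull-back. It acts on $T$ by multiplication and on $\varpi$ through $N$.

The local cohomology of $M$ along the zero section lies in degree $g$. The cycle
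class of the zero section therefore gives a morphism
$$e:R\longrightarrow H^g_0(M)\longrightarrow M[g]$$
in the derived category of $U$-equivariant $\Lambda$-modules.

Choose $a\in\cO_E$ whose divisor has support exactly $S$, and let $\tilde A$ be the
projective limit of copies of $A$ under the \'etale isogeny $a$. The group $U$ acts
on $\tilde A$ by automorphisms. The inverse image of $A[a^\infty]$ in $\tilde A$ is
the constant group $E_S$. The map $\Spec\Lambda\to A$ lifts canonically to a
$U$-equivariant map $j:\Spec\Lambda\to\tilde A$.

Fix a prime $\fc\notin S$, not over $p$, with $\bar\psi(\fc)\bN\fc\ne1$ in $\F$. It
exists because the cyclotomic character modulo $p$ is ramified at $\bar\Sigma_p$
and $\bar\psi$ is not. The group $A[\fc]$ lifts to $\tilde A$ and acts by
translations. Let $\pi$ be the idempotent $1-\bN\fc^{-1}\sum_{t\in A[\fc]}[t]$,
which commutes with $U$. Translations act trivially on $H^*(A,\Omega^g)$, and hence
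\begin{equation}\label{e:acyclic}
\pi H^*(\tilde A,\Omega^g)=0 .
\end{equation}

Let $C$ be the image under $\pi$ of the complex of global sections of the Godement
resolution of $\Omega^g$ on $\tilde A$. Let $C_1\subset C$ consist of the sections
supported in a compact subset of $E_S\times A[\fc]$. Let $C_0\subset C_1$ be
defined in the same way by $(E_S\setminus\{0\})\times A[\fc]$. The complexes $C_0$
and $C_1$ have cohomology in degree $g$ only, and $H^g(C_0)\to H^g(C_1)$ is
injective. Let $\cS$ be the module of compactly supported locally constant
functions $E_S\to R$, with $(uf)(z)=f(uz)$, and let $\cS_0=\{f\in\cS: f(0)=0\}$.
Applying $\pi$ to cycle classes gives $U$-equivariant maps $\cS\to H^g(C_1)$ and
$\cS_0\to H^g(C_0)$.

Pull-back by $j$ kills $C_0$, and $C$ is acyclic by (\ref{e:acyclic}). So we obtain
a morphism
$$\Eis:\ \cS_0\longrightarrow C_0[g]\simeq (C/C_0)[g-1]
\stackrel{j^*}{\longrightarrow}M[g-1]$$
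in the derived category of $R[U]$-modules. Under these identifications the
inclusion $C_1/C_0\to C/C_0$ is, up to sign and shift, the connecting morphism of
$H^g(C_0)\to H^g(C_1)\to H^g(C_1/C_0)$. Moreover $j^*$ sends $C_1$ to sections
supported on the zero section, and it sends the class of $f\in\cS$ to
$(1-\bN\fc^{-1})f(0)$ times the class of that section. Thus, if
$\partial\in\Ext^1_U(R,\cS_0)$ is the class of $0\to\cS_0\to\cS\to R\to0$, then
\begin{equation}\label{e:boundary}
\Eis\circ\,\partial=\pm(1-\bN\fc^{-1})\,e .
\end{equation}

\subsection{The complex formula}
Put $\fP=\prod_{\fp\in\Sigma_p}\fp$. A point $x$ of
$\hat A[\fP]=\fP^{-1}\cO_{E,S}/\cO_{E,S}$ gives a map $x^*:M\to R$,
$m\mapsto(m/\varpi)(x)$. For $\alpha\in\fc^{-1}\fP^{-1}\cO_{E,S}$ put
$c(\alpha)=1-\bN\fc^{-1}$ if $\alpha$ is integral at $\fc$, and
$c(\alpha)=-\bN\fc^{-1}$ otherwise. The next lemma is the simplest case of the
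computation in \cite[Section 3]{ks}.

\begin{lemma}\label{l:complex}
Let $f\in\cS_0$. Let $\Gamma\subset\cO_E^*$ be a torsion-free subgroup of finite
index which fixes $f$ and $x$ and has $N(\Gamma)=1$. Then the value of
$x^*\Eis(f)\in H^{g-1}(\Gamma,R)$ on the fundamental class is
$$\pm\,\Omega_E\sum_{\alpha\in(x+\fc^{-1}\cO_{E,S})/\Gamma}
\frac{c(\alpha)f(\alpha)}{N(\alpha)\,|N(\alpha)|^{2s}}\ \Bigg|_{s=0},$$
with a sign depending only on $g$ and the orientation.
\end{lemma}

\begin{proof}
The cycle $\pi f$ comes from a $\Gamma$-invariant cycle $D$ of degree zero on one
layer $X$ of the tower $\tilde A(\C)$, and we may assume $x\notin|D|$. By
(\ref{e:acyclic}) at that layer, there is a unique class in
$\pi H^{g-1}_\Gamma(X\setminus|D|,\Omega^g)$ with residue $D$. Its pull-back to $x$
is $x^*\Eis(f)$.

Let $u\in\Gamma$ act on $y\in\R_{>0}^g$ by $y_i\mapsto|\sigma_i(u)|^{-2}y_i$, and
let $Y$ be the subspace $\prod y_i=1$. Equivariant cohomology is computed by
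invariant currents on $X\times Y$, with differential $\bar\partial+d_y$. On
$\C\times\R_{>0}$ the form $e^{-y|z|^2}d(y\bar z)\wedge dz$ is closed. It differs
by the differential of $e^{-y|z|^2}dz/z$ from the current $\bar\partial(dz/z)$,
which represents the cycle class of $0$. Take the product of these forms over the
$g$ coordinates, and sum its translates over the inverse image of $D$ in $\C^g$.
This gives a closed invariant form $\Theta$ on $X\times\R_{>0}^g$.

Write $y=ty'$ with $y'\in Y$. As $t\to\infty$ the form $\Theta$ tends to the
current of $D$. As $t\to0$ it decays exponentially, by Poisson summation and
$\deg D=0$. So the integral of $\Theta$ over $0<t<\infty$ is a current on
$X\times Y$ which is fixed by $\pi$, is smooth off $|D|$, and has differential
$\pm D$. Up to sign it represents the class above. Its restriction to $x$,
integrated over $Y/\Gamma$, is $\pm dz_1\wedge\dots\wedge dz_g$ times the value at
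$s=0$ of the entire function
$$\int_{\R_{>0}^g/\Gamma}\ \sum_\alpha c(\alpha)f(\alpha)\prod_{i}
\overline{\sigma_i(\alpha)}\,e^{-y_i|\sigma_i(\alpha)|^2}y_i^{s}\,dy_i .$$
For large real $s$ this unfolds to $\Gamma(s+1)^g$ times the series in the lemma.
\end{proof}

\subsection{The Stickelberger elements}
Define $\ell:M\to R$ by $\ell(\mu\varpi)=\int_{\cO_\Sigma^*}\varepsilon\,d\mu$.
Then $\ell(um)=\psi_S(u)\ell(m)$ for $u\in U$. From now on we let $E_S^*$ act on
$R[H]$-valued functions by the twisted rule
$$(a\star f)(z)=\psi_S(a)^{-1}\rho_S(a)^{-1}f(az).$$
For this action $\ell\circ\Eis$ lies in $\Ext^{g-1}_U(\cS_0,R)$, where $U$ acts
trivially on $R$.

For $v\in S$, let $\kappa_v$ be the $1$-cocycle on $E_v^*$ given by
$$\kappa_v(a)=\psi_v\rho_v\cdot\bigl(1_{a^{-1}\cO_v}-1_{\cO_v}\bigr).$$
Its values are functions of compact support in $E_v^*$. The product of the
$\kappa_v$ restricts to a class $\kappa\in H^{|S|}(U',\cS_0\otimes R[H])$.

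\begin{definition}\label{d:theta}
The \emph{Stickelberger element} is
$$\theta_S(\psi,\rho)=\bigl(1-\psi(\fc)^{-1}\rho(\fc)^{-1}\bN\fc^{-1}\bigr)^{-1}
\bigl\langle(\ell\circ\Eis)\cup\kappa,\,[U']\bigr\rangle\ \in\ \cO[H].$$
\end{definition}

The first factor is a unit by the choice of $\fc$.

\begin{proposition}\label{p:interp}
There is a constant $c_\psi\in\C^*$, independent of $\rho$, with
$$\val(c_\psi)=\val(\Omega_E)+\sum_{\fp\in\Sigma_p}\frac{b_\fp}{p-1},$$
such that for every character $\lambda$ of $H$, with
$\psi_\lambda=\psi\cdot\lambda\rho$,
$$\lambda(\theta_S(\psi,\rho))=c_\psi\prod_{b_\fp\ne0}\lambda\rho(\fp)^{-1}
\prod_{b_\fp=0}\Bigl(1-\frac1{p\,\psi_\lambda(\fp)}\Bigr)\,L_S(\psi_\lambda,0).$$
Here $L_S$ is the $L$-function without the Euler factors at $S$.
\end{proposition}

\begin{proof}
Let $J=\prod_{v\in S}\cO_v^*$ and $\Gamma_0=U'\cap\cO_E^*$. After division of
functions by $\psi_S\rho_S$, the class $\kappa$ is pulled back from a generator of
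$H^{|S|}(\Z^S,\Z[\Z^S])$. Hence $\kappa\cap[U']$ is the image of
$\pm\sum_a[\Gamma_0]\otimes\psi_S\rho_S1_{aJ}$, where $a$ runs over $E_S^*/U'J$.

Extend $\varepsilon$ by zero to $\cO_\Sigma/\fP$ and expand it in additive
characters. This gives $\ell=\sum_x\hat\varepsilon(x)x^*$, where
$\hat\varepsilon=\prod\hat\varepsilon_\fp$ satisfies
$\hat\varepsilon(ux)=\varepsilon(u)^{-1}\hat\varepsilon(x)$. Apply Lemma
\ref{l:complex} to a small subgroup of $\Gamma_0$. We find that the image under
$\lambda$ of the pairing in Definition \ref{d:theta} is $\pm[U:U']\Omega_E$ times
the regularized sum
$$\sum_{0\ne\alpha\in\fc^{-1}\fP^{-1}\cO_{E,S}/U}
c(\alpha)\,\hat\varepsilon(\alpha)\,\psi_S(\alpha)\,\lambda\rho_S(\alpha)\,
N(\alpha)^{-1}.$$
Since $\Pic(\cO_{E,S})=0$, this is a sum over ideals prime to $S$. By
(\ref{e:idelic}) it equals $L_S(\psi_\lambda,0)$ times factors at $\fc$ and at
$\Sigma_p$. The factor at $\fc$ is the one removed in Definition \ref{d:theta}. If
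$b_\fp=0$, then $\hat\varepsilon_\fp=1_{\cO_\fp}-p^{-1}1_{\fp^{-1}}$, which gives
the stated factor. If $b_\fp\ne0$, then $\hat\varepsilon_\fp$ is supported on the
elements with a simple pole at $\fp$, where it is $p^{-1}$ times a Gauss sum of
$\omega^{-b_\fp}$. By Stickelberger's theorem this Gauss sum has valuation
$b_\fp/(p-1)$. The pole contributes $1$ to $\val(N(\alpha)^{-1})$, and it
contributes the factor $\lambda\rho(\fp)^{-1}$.
\end{proof}

It follows that $\theta_S(\psi,\rho)$ is functorial in $H$. Also, adding a place
$v\nmid p$ to $S$ multiplies it by $1-\psi(v)\rho(v)$, up to a unit.

The next argument follows Dasgupta and Spiess \cite{ds}. Suppose that $\bar\psi$ is
trivial on the decomposition group $G_v$, so that $\psi_v\equiv1\pmod\fm$. Working
modulo $\fm$, put
\begin{equation}\label{e:kappa}
\kappa_v'=\kappa_v-d(1_{\cO_v}),
\end{equation}
where $d$ is the coboundary. Then $\kappa'_v(a)$ is a function on $E_v$ with values
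in $I$, and its value at $0$ is $1-\rho_v(a)^{-1}$.

\begin{lemma}\label{l:lower}
Let $S_1=\{v\in S:\bar\psi(G_v)=1\}$. If $S_1\ne S$, then
$\ord\theta_S(\psi,\rho)\ge|S_1|$.
\end{lemma}

\begin{proof}
Replace $\kappa_v$ by $\kappa'_v$ for $v\in S_1$. The factor at a place of
$S\setminus S_1$ vanishes at $0$, so the product changes by the coboundary of a
cochain with values in $\cS_0\otimes\F[H]$. The new product has values in
$\cS_0\otimes I^{|S_1|}$.
\end{proof}

\section{The refined class number formula}\label{s:cnf}

Here we prove the analogue of the formula of Gross.

\subsection{The class of the zero section}
Let $m_1,\dots,m_g$ be a $\Z_p$-basis of the continuous homomorphisms
$\cO_\Sigma^*\to\Z_p$. The functional
$\ell_0(\mu\varpi)=\int_{\cO_\Sigma^*}N^{-1}d\mu$ on $M$ is $U$-invariant. The
following lemma plays the part of the residue formula of Colmez \cite{co}.

\begin{lemma}\label{l:euler}
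In $H^g(U',R)$ the class $\ell_0\circ e$ is a unit multiple of
$m_1\cup\dots\cup m_g$.
\end{lemma}

\begin{proof}
The group $H^g(U',R)$ is torsion-free, so we may invert $p$. Let
$\cD\supset\Lambda$ be the ring of locally analytic distributions on $T$. It is the
ring of rigid functions on the open polydisc with coordinates $t_i-1$. Consider the
Koszul complex $\cD\otimes\bigwedge^\bullet T$ on $\log t_1,\dots,\log t_g$. It is
$U$-equivariant, and it is dual to the locally analytic de Rham complex of $T$. It
resolves the space $\cD^\infty$ of distributions on locally constant functions
\cite[Section 3]{st}. Its top term is $\cD\varpi$. The Haar distribution of mass
one therefore gives a morphism
$$e':R\longrightarrow\cD^\infty\longrightarrow\cD\varpi[g]$$
in the derived category of $U$-equivariant $\Lambda$-modules.

We claim that $e'=\pm e$. The elements $t_i-1$ form a regular sequence on $\cD$, so
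$\Ext^i_\Lambda(R,\cD\varpi)=0$ for $i<g$. It is thus enough to compare the two
classes in $\Ext^g_\Lambda(R,\cD\varpi)$, without the action of $U$. This can be
done after localizing at the origin. There the Haar distribution is the function
$1$, and $\log t_i/(t_i-1)$ is a unit with value $1$. So both classes are given, up
to sign, by the symbol $\varpi/\prod(t_i-1)$.

Let $l_1,\dots,l_g$ be the coordinates of
$\log:\cO_\Sigma^*\to\cO_\Sigma\otimes\Q_p$ in our basis of $T$. The Jacobian of
$\log$ is $N^{-1}$. So $\ell_0$ is the pairing with the form
$dl_1\wedge\dots\wedge dl_g$ on $\cO_\Sigma^*$, extended by zero. Since
$u^*l_i-l_i$ is the constant $l_i(u)$, the connecting maps of the de Rham complex
send this form to $\pm(l_1\cup\dots\cup l_g)\cdot1_{\cO_\Sigma^*}$. Hence
$$\ell_0\circ e=\pm(1-p^{-1})^{|\Sigma_p|}\,l_1\cup\dots\cup l_g .$$
On $1+\fP$ the logarithm preserves measure, and it is injective because
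$\mu_p\not\subset E_\fp$. Its image therefore has measure $p^{-|\Sigma_p|}$. So
$l_1\cup\dots\cup l_g$ is a unit multiple of
$p^{|\Sigma_p|}m_1\cup\dots\cup m_g$.
\end{proof}

\subsection{The formula}
Write $S=\{v_1,\dots,v_s\}$, and let $(u_j)$ be a basis of $U'$. The \emph{refined
regulator} $\det_E\in I^{s-1}/I^s$ is the determinant of the square matrix whose
rows are $(m_i(u_j))_j$ for $1\le i\le g$ and $(\rho_{v_i}(u_j)-1)_j$ for
$1\le i<s$.

\begin{theorem}\label{t:cnf}
Suppose that $\bar\psi=1$. Then there is $c\in\F^*$ such that in $\F[H]$
$$\theta_S(\psi,\rho)\equiv c\cdot{\det}_E\pmod{I^s}.$$
\end{theorem}

\begin{proof}
We work with coefficients in $\F[H]/I^s$ and index the places by $1,\dots,s$. Put
$$\beta=\sum_{i=1}^s(-1)^{i-1}\,\kappa'_1\times\dots\times\kappa'_{i-1}\times
1_{\cO_{v_i}}\times\kappa_{i+1}\times\dots\times\kappa_s .$$
By (\ref{e:kappa}), $d\beta=\kappa-\kappa'_1\times\dots\times\kappa'_s=\kappa$.
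When the values of $\beta$ are evaluated at $0\in E_S$, only the last term
survives. Hence $\kappa=\pm\partial\beta(0)$, where
$$\beta(0)=\pm(\rho_{v_1}-1)\cup\dots\cup(\rho_{v_{s-1}}-1)
\in H^{s-1}(U',I^{s-1}/I^s).$$
By (\ref{e:boundary}), $\theta_S(\psi,\rho)$ is a unit times
$\langle(\ell\circ e)\cup\beta(0),[U']\rangle$. As $\bar\psi=1$, we have
$\ell\equiv\ell_0\pmod\fm$. Now apply Lemma \ref{l:euler}.
\end{proof}

\section{The main theorem}\label{s:main}

We now state the main theorem and derive the results of the introduction from it.

Let $\psi_1,\dots,\psi_t$ be Hecke characters of number fields $F_1,\dots,F_t$, of
CM types $\Sigma_1,\dots,\Sigma_t$. Let $n_{ij}$, for $1\le i\le t$ and
$1\le j\le m$, be integers. A Dirichlet character is viewed as a character of $F_i$
through the norm. Put
$$\cL_j(\chi)=\prod_iL(\psi_i\chi,0)^{n_{ij}},\qquad
a_j(q)=\sum_in_{ij}\sum_{\bN\fq=q}\psi_i(\fq),$$
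where $q$ is a prime number.

\begin{theorem}\label{t:main}
Assume that $a_1,\dots,a_m$ are linearly independent over $\C$ on the complement of
every finite set of primes. Let $P\in\C[X_1,\dots,X_m]$ be non-zero, and let $B>0$.
Then there are $\gg X(\log X)^B$ primitive Dirichlet characters $\chi$ of conductor
at most $X$ such that $L(\psi_i\chi,0)\ne0$ for all $i$ and
$P(\cL_1(\chi),\dots,\cL_m(\chi))\ne0$. The same is true with $|\cL_j(\chi)|$ in
place of $\cL_j(\chi)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:av}]
The system $H^1(A_j)$ is attached to a representation of the Weil group of $\Q$,
whose restriction to a subgroup of finite index is the sum of the Hecke characters
of $A_j$ over a field of complex multiplication \cite{yo}. Each irreducible
constituent is induced from the product of an Artin representation and a
quasi-character \cite[2.2.3]{ta}. This quasi-character restricts to one of those
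Hecke characters. So, after a shift by the norm, it is of some CM type in our
sense. Brauer's theorem, applied to the Artin factors, now gives $\psi_i$ and
$n_{ij}$ such that
$$L(A_j,\chi,s+1)=\prod_iL(\psi_i\chi,s)^{n_{ij}}$$
for all $\chi$. For almost all $q$ the number $qa_j(q)$ is the trace of Frobenius
on $A_j$. By Faltings' theorem, the rational Tate modules of the $A_j$ are
semisimple and no two have a common constituent. So their characters are linearly
independent. By the Chebotarev theorem the hypothesis of Theorem \ref{t:main}
holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:isog}]
Let $A$ and $A'$ be isogenous to $\prod A_j^{\alpha_j}$ and
$\prod A_j^{\alpha'_j}$, with the $A_j$ as in Theorem \ref{t:av}. If
$\alpha\ne\alpha'$, apply that theorem to
$P=\prod X_j^{\alpha_j}-c\prod X_j^{\alpha'_j}$.
\end{proof}

\section{The decomposition of the refined regulator}\label{s:reg}

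In this section we split the refined regulator into factors and show how to make
them non-zero. Let $\psi$ be a Hecke character of $F$ of type $\Sigma$, and let
$\tilde F\supset F$ be a finite Galois extension of $\Q$.

\begin{assumption}\label{a:a}
The following conditions hold.
\begin{enumerate}
\item The prime $p$ splits completely in $\tilde F$, and $p>2[\tilde F:\Q]+1$. The
character $\psi$ is unramified over $p$, and $\bar\psi$ has values in $\F_p^*$.
\item Let $L/F$ be the extension cut out by $\bar\psi$. No completion of $L$ over
$\Sigma_p$ contains $\mu_p$.
\item There are a prime $r\ne p$ unramified in $\tilde F$ and a Dirichlet character
$\chi_0$ modulo $r$, of order $p-1$, such that $\psi\chi_0^{-1}$ is unramified over
$r$.
\end{enumerate}
\end{assumption}

The group $\Delta=\Gal(L/F)$ is cyclic of order $p-1$. The extension $L/F$ is
totally ramified at $\Sigma_p$ and over $r$, and unramified at $\bar\Sigma_p$. So
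every field $E$ between $F$ and $L$, with the lifted type, satisfies Definition
\ref{d:adm}(1). Characters of $\Delta$ are taken with values in $\F_p^*$.

Let $S$ be a finite set of places of $F$, none over $p$. We assume that it contains
the places where $\psi$ ramifies, and that $\Pic(\cO_{E,S})=0$ for every such $E$.
Let $\rho=(\rho^{(0)},\dots,\rho^{(l)}):G_F\to H=(\Z/p^n)^{l+1}$ be unramified
outside $S$. We call $\rho$ \emph{pointed} if $\rho^{(0)}$ is non-zero modulo $p$
on $G_v$ for all $v\in S$. Over $E$ we use the restriction of $\rho$ and the places
over $S$.

\subsection{The decomposition}
Put $K=\F(x_0,\dots,x_l)$ and $U_L=\cO_{L,S}^*$. Let $X_L$ be the group of divisors
$\sum n_ww$, on the places of $L$ over $S$, with $\sum n_w=0$. Consider the
$\Delta$-equivariant map
$$\delta:U_L\otimes K\longrightarrow(\cO_{L,\Sigma}^*\otimes K)\oplus(X_L\otimes K),
\qquad u\longmapsto\Bigl(u,\ \sum_w\bar\rho_w(u)\,w\Bigr).$$
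Both sides are isomorphic to $K[\Delta]^g\oplus(X_L\otimes K)$, where
$g=[F:\Q]/2$. For a character $\eta$ of $\Delta$, let $\det_\eta$ be the
determinant of $\delta$ on the $\eta$-eigenspaces, in bases defined over $\F_p$. It
is a homogeneous polynomial. For $\eta\ne1$ its degree is
$$s(\eta)=\#\{v\in S:\eta(G_v)=1\}.$$
Take invariants under $\Gal(L/E)$, whose order is prime to $p$. This shows that, up
to a factor in $\F^*$,
\begin{equation}\label{e:fac}
{\det}_E=\prod_{\eta(\Gal(L/E))=1}{\det}_\eta .
\end{equation}

\begin{lemma}\label{l:add}
Let $v\notin S$, $v\nmid p$, be a place with $\rho^{(0)}(v)\not\equiv0\pmod p$.
Adding $v$ to $S$ does not change $\ker\delta$, and it multiplies each $\det_\eta$
by a non-zero polynomial.
\end{lemma}

\begin{proof}
Both $U_L$ and $X_L$ are extended by the free group on the places $w\mid v$. On the
quotients $\delta$ is diagonal, with non-zero entries
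$-\bar\rho(\mathrm{Frob}_w)$.
\end{proof}

We shall lower the dimension of $\ker\delta$ by adding ramified primes, in the
manner of Mazur and Rubin \cite{mr}. The tool is the following fact of linear
algebra.
\begin{quote}
$(*)$ Let $\Phi_0,\Phi_1$ be linear maps between the same two finite-dimensional
$K$-spaces, and let $x$ be a new variable. Then
$\dim\ker(\Phi_0+x\Phi_1)\le\dim\ker\Phi_0$. If equality holds, then
$\Phi_1(\ker\Phi_0)\subset\operatorname{im}\Phi_0$.
\end{quote}

\subsection{Removing the zero factors}

\begin{lemma}\label{l:enlarge}
Let $\rho$ be pointed. One can add to $S$ at most $2\operatorname{rank}U_L$ places,
all split in $L$, and add coordinates to $\rho$, so that the new homomorphism is
pointed and all its factors $\det_\eta$ are non-zero.
\end{lemma}

\begin{proof}
Suppose that $\det_\eta=0$. It is enough to lower $\dim\ker\delta$ by adding two
places and one coordinate.

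Choose $a\ne0$ in the $\eta$-eigenspace of $\ker\delta$. Choose a non-zero linear
form $\phi$ on the $\eta$-eigenspace of the target which kills the image. Write
$\phi(u,\sum n_ww)=b_\Sigma(u)+\sum c_wn_w$, with $c_{\sigma w}=\eta(\sigma)c_w$.
Let $L'$ be the maximal elementary abelian $p$-extension of $L$ unramified outside
$S\cup\Sigma_p$. By class field theory
$$\Gal(L'/L)=\bigl((L_S^*\times\cO_{L,\Sigma}^*)/U_L\bigr)\otimes\F_p .$$
As $\phi\delta=0$, the maps $c_w\bar\rho_w$ and $b_\Sigma$ define a homomorphism
$b:\Gal(L'/L)\to K$. It is not a multiple of $\bar\rho$, since $\phi\ne0$ and all
$\bar\rho_w$ are non-zero. The elements on which $\rho^{(0)}$ is non-zero modulo
$p$ generate $\Gal(L'/L)$. So there are two such elements $h,h'$ with
$$b(h)/\bar\rho(h)\ne b(h')/\bar\rho(h').$$

Put $L_n=L(\mu_{p^n})$ and $L''=L_n(U_L^{1/p^n})$. Since $\mu_p\not\subset L$, the
maximal abelian $p$-extension of $L$ in $L''$ is cyclotomic. It is totally ramified
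at $\bar\Sigma_p$, and so $L'\cap L''=L$. Also $U_L/U_L^p$ injects into
$L_n^*/L_n^{*p}$. By the Chebotarev theorem we find two primes of $L_n$ of degree
one, over different new rational primes, with the following properties. Their
Frobenius elements on $L'$ are $h$ and $h'$. Their $p^n$th power residue symbols
$\log,\log':U_L\to\Z/p^n$ are equal. The value $\log(a)\in K$ is non-zero. Let
$\fQ,\fQ'$ and $\fq,\fq'$ be the primes of $L$ and of $F$ below them.

We have $\Pic(\cO_{F,S})=0$ and $\log=\log'$ on $\cO_{F,S}^*$. So there is a
character $\nu:G_F\to\Z/p^n$ which is trivial on $G_v$ for $v\in S$, is unramified
outside $\fq,\fq'$, and is given on the local units there by $\log$ and $-\log'$.
Add $\fq,\fq'$ to $S$, and add $\nu$ to $\rho$ with variable $x$. The new map
$\delta$ is $\Phi_0+x\Phi_1$, where $\Phi_1(u)=\sum_{w\mid\fq\fq'}\nu_w(u)w$. By
Lemma \ref{l:add}, $\ker\Phi_0$ is the old kernel. Extend $\phi$ by putting
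$c_w=b(\mathrm{Frob}_w)/\bar\rho(\mathrm{Frob}_w)$ at the new places. By the
reciprocity law for $b$ it kills $\operatorname{im}\Phi_0$. But
$$\phi(\Phi_1a)=(p-1)(c_\fQ-c_{\fQ'})\log(a)\ne0 .$$
By $(*)$ the kernel has become smaller.
\end{proof}

\subsection{Homomorphisms coming from $\Q$}
For a prime $q\equiv1\pmod{p^n}$ let $\rho_q:G_\Q\to\Z/p^n$ be a surjection of
conductor $q$. We now assume that $S$ is the set of all places over a finite set of
rational primes, again written $S$, which contains those ramified in $\tilde F$. We
assume that $\rho=(\rho_{q_0},\dots,\rho_{q_l})$ with all $q_j\in S$, that $q_0$ is
unramified in $\tilde F$ and $L$, and that $\rho_{q_0}$ is non-zero modulo $p$ on
the decomposition group of each prime in $S$. The Galois closure $\tilde L$ of
$L\tilde F$ over $\Q$ has degree prime to $p$, so $\rho$ is pointed.

\begin{lemma}\label{l:dirichlet}
Let $\eta$ be a faithful character of $\Delta$ with $\det_{\eta^{-1}}=0$. Then
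there is a prime $q\notin S$ with $q\equiv1\pmod{p^n}$ and
$\rho_{q_0}(q)\not\equiv0\pmod p$, such that adding $q$ to $S$ and $\rho_q$ to
$\rho$ lowers the dimension of the $\eta^{-1}$-eigenspace of $\ker\delta$.
\end{lemma}

\begin{proof}
Let $\tilde\Sigma_p$ be the set of primes of $\tilde F$ over $\Sigma_p$, and let
$k$ be the fixed field of its stabilizer in $\Gal(\tilde F/\Q)$. Then $k\subset F$
is the smallest CM field from which $\Sigma$ is lifted.

\smallskip\noindent\emph{Selmer groups.}
For a summand $W$ of the semisimple $\F[G_k]$-module $\Ind_F^k\eta$, let
$\Sel^*(W)\subset H^1(k,W^\vee)\otimes K$ consist of the classes $b$ that are
unramified outside $S\cup\Sigma_p$ and satisfy
$$b_v\in\bar\rho\cup\bigl(H^0(k_v,W^\vee)\otimes K\bigr)\qquad(v\in S).$$
Let $\Sel(W)\subset H^1(k,W(1))\otimes K$ be defined by the orthogonal local
conditions. At $\Sigma_p$ the condition is $a_v=0$, and at $S$ it is
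$\bar\rho\cup a_v=0$. By Shapiro's lemma and Kummer theory, $\Sel(\Ind_F^k\eta)$ is
the $\eta^{-1}$-eigenspace of $\ker\delta$. So $\Sel(W)\ne0$ for some simple $W$.

If $\mathcal F_v$ denotes the local condition of $\Sel^*(W)$, the formula of
Greenberg and Wiles \cite[8.7.9]{nsw} reads
$$\dim\Sel^*(W)-\dim\Sel(W)=h^0(k,W^\vee)-h^0(k,W(1))
+\sum_v\bigl(\dim\mathcal F_v-h^0(k_v,W^\vee)\bigr).$$
The global terms vanish by Assumption \ref{a:a}(3). Each complex place contributes
$-\dim W$. Each prime in $\Sigma_p$ contributes $\dim W$, by Assumption
\ref{a:a}(2), and there are $[k:\Q]/2$ of them. All other places contribute $0$.
So we may choose non-zero classes $a\in\Sel(W)$ and $b\in\Sel^*(W)$.

\smallskip\noindent\emph{An element of order prime to $p$.}
Put $L_1=\tilde L(\mu_{p^n})$, and let $\Pi$ be the prime-to-$p$ part of the
abelian group $\Gal(L_1/\tilde F)$. By Assumption \ref{a:a}(3), inertia at $r$
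provides an element $\tau\in\Pi$ which fixes $\mu_p$ and acts on $\Ind_F^\Q\eta$ as
a scalar $\zeta$ of order $p-1$. For $\sigma\in G_\Q$ put
$\eta^\sigma(h)=\eta(\sigma^{-1}h\sigma)$. We claim that some $h_0\in\Pi$ fixes
$\mu_p$ and satisfies
\begin{equation}\label{e:h0}
\eta^\sigma(h_0)=1\iff\sigma\in G_k .
\end{equation}

For each prime $\mathcal P\mid p$ of $\tilde F$ take an inertia element in $\Pi$
acting on $\mu_p$ by $u_{\mathcal P}\in\F_p^*$, and let $h$ be their product. Then
$\eta^\sigma(h)=\prod_{\mathcal P\in\sigma\tilde\Sigma_p}u_{\mathcal P}^{\,i}$ for
a fixed $i$ prime to $p-1$. Restrict to the group of those $(u_{\mathcal P})$ whose
product is $1$. If $\sigma\in G_k$, then $\eta^\sigma(h)=\eta(h)$. If
$\sigma\notin G_k$, then $\sigma\tilde\Sigma_p$ and $\tilde\Sigma_p$ are different
sets of the same size, and $\eta^\sigma(h)/\eta(h)$ takes every square in $\F_p^*$
as a value. Since $(p-1)/2>[\tilde F:\Q]$, the kernels of these ratios do not cover
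the group. Take $h$ outside all of them, and multiply it by the power of $\tau$
that makes $\eta$ trivial. This proves the claim.

\smallskip\noindent\emph{The choice of $q$.}
The normal subgroup $\Pi$ of $\Gal(L_1/k)$ has order prime to $p$ and has no
invariants on $W(1)$ or $W^\vee$. So $a$ and $b$ restrict to non-zero
$G_k$-equivariant homomorphisms on $G_{L_1}$. As $W$ is simple, their images span
$W(1)\otimes K$ and $W^\vee\otimes K$. Let $L_2$ be the Galois closure over $\Q$ of
the extension of $L_1$ cut out by $a$, by $b$, by $\rho_{q_0}$ and by the $p^n$th
roots of the primes in $S$. The abelian $p$-group $\Gal(L_2/L_1)$ is a sum of
eigenspaces for $\Pi$. The element $\tau$ acts on the four quotients just named by
$\zeta$, $\zeta^{-1}$, $1$, $1$. An element of $\Pi$ that moves $\mu_p$ separates
the last two. So the four quotients are independent. We can therefore choose
$h_1\in\Gal(L_2/L_1)$ which fixes the $p^n$th roots and has
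$$\langle a(h_1),b(h_1)\rangle\ne0,\qquad\rho_{q_0}(h_1)\not\equiv0\pmod p .$$

Lift $h_0$ to an element of order prime to $p$ in $\Gal(L_2/\tilde F)$, and let $q$
be a new prime with Frobenius $h=h_0h_1$. Then $q\equiv1\pmod{p^n}$, and $\rho_q$
is trivial on the decomposition groups at $S$. By (\ref{e:h0}) there is one prime
$\fq\mid q$ of $k$ at which $W$ is locally trivial, and at the others $W(1)$ has no
local cohomology. Also $a(h)=a(h_1)$ and $b(h)=b(h_1)$.

\smallskip\noindent\emph{The dimension drops.}
Let $V\supset\Sel(W)$ be obtained by dropping the conditions over $q$. The new
Selmer group is the kernel of $\Phi_0+x\Phi_1$, where
$\Phi_0,\Phi_1:V\to H^2(k_\fq,W(1))\otimes K$ are the cup products with $\bar\rho$
and $\rho_q$. We have $\ker\Phi_0=\Sel(W)$. Suppose that $\Phi_1a=\Phi_0a_1$ for
some $a_1\in V$. Locally at $\fq$ we have $b=\bar\rho\cup w$, with
$w=b(h)/\bar\rho(h)$. By global reciprocity $\langle a_1,b\rangle_\fq=0$, and hence
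$\langle\rho_q\cup a,w\rangle_\fq=0$. But $a$ is unramified at $\fq$ and $\rho_q$
is ramified modulo $p$. So this pairing is a non-zero multiple of
$\langle a(h),b(h)\rangle$, a contradiction. By $(*)$ the Selmer group of $W$
becomes smaller, and those of the other summands do not grow.
\end{proof}

\section{The proof}\label{s:proof}

\subsection{The product formula}
We keep Assumption \ref{a:a} and the notation at the beginning of Section
\ref{s:reg}. For a character $\eta$ of $\Delta$ put
$\psi_\eta=\psi\cdot\omega(\eta\bar\psi^{-1})$, whose reduction is $\eta$. Put
$\theta_\eta=\theta_S(\psi_\eta,\rho)$, so that
$\theta_{\bar\psi}=\theta_S(\psi,\rho)$. For $F\subset E\subset L$, let $\theta_E$
be the Stickelberger element of
$(\psi\cdot\omega(\bar\psi^{-1}))\circ N_{E/F}$, a character with trivial
reduction.

\begin{proposition}\label{p:product}
Up to a unit of $\cO[H]$ we have
$\theta_E=\prod_{\eta(\Gal(L/E))=1}\theta_\eta$.
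\end{proposition}

\begin{proof}
We compare the two sides by Proposition \ref{p:interp}. The $L$-functions agree by
class field theory. Let $d=[E:F]$ and $\fp\in\Sigma_p$. The exponents $b_\fp$ of
the $\psi_\eta$ are the residues of $1+i(p-1)/d$ modulo $p-1$, for $0\le i<d$. The
exponent for $E$ is the residue of $d$. An exponent $0$ occurs only if $d=p-1$. It
then occurs once on each side, and the two extra factors at $\fp$ agree. In all
cases the sum of the numbers $b_\fp/(p-1)$ on the right exceeds the one on the left
by $(d-1)/2$.

The abelian scheme for $E$ is $\cO_E\otimes_{\cO_F}A$, where $A$ is the one for
$F$. The completion of $E$ over $\fp$ is totally and tamely ramified over $\Q_p$,
so its discriminant has valuation $d-1$. Comparing Lie algebras gives
$$\val(\Omega_E)=d\cdot\val(\Omega_F)+|\Sigma_p|(d-1)/2 .$$
So the constants on the two sides have the same valuation. The remaining factors
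are elements of $H$.
\end{proof}

The next proof uses the inversion over subfields from Step 1 of the proof of the
main theorem in \cite{tan}.

\begin{theorem}\label{t:order}
Let $\rho$ be pointed, and assume that $\det_\eta\ne0$ for every faithful $\eta$.
If $n$ exceeds a bound depending only on $p$, $[F:\Q]$ and $|S|$, then
$$\ord\theta_S(\psi,\rho)=\#\{v\in S:\bar\psi(G_v)=1\}.$$
\end{theorem}

\begin{proof}
Enlarge $S$ and $\rho$ as in Lemma \ref{l:enlarge}, by $f$ places, and mark the new
objects with a prime. The number $f$ is bounded independently of $n$, so we may
assume $p^n>(p-1)(|S|+f)$. By (\ref{e:fac}) every $\det'_E$ is non-zero. Theorem
\ref{t:cnf} and Proposition \ref{p:product} give, up to $\F^*$,
$$\prod_{\eta(\Gal(L/E))=1}[\theta'_\eta]=\prod_{\eta(\Gal(L/E))=1}{\det}'_\eta$$
for every $E$. M\"obius inversion gives, again up to $\F^*$,
\begin{equation}\label{e:moebius}
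\prod_{\eta\ \text{faithful}}[\theta'_\eta]=\prod_{\eta\ \text{faithful}}{\det}'_\eta .
\end{equation}
A faithful $\eta$ is ramified over $r$. So Lemma \ref{l:lower} shows that
$[\theta'_\eta]$ has degree at least $s(\eta)+f=\deg\det'_\eta$. By
(\ref{e:moebius}) equality holds.

Now set the new variables equal to zero. By Lemma \ref{l:add} and the hypothesis,
the right side of (\ref{e:moebius}) stays non-zero. So the image of
$\theta'_{\bar\psi}$ in $\cO[H]$ has order $s(\bar\psi)+f$. Up to a unit, this
image is $\theta_{\bar\psi}$ times $f$ Euler factors, each of order one.
\end{proof}

\subsection{The end of the proof}
We now prove Theorem \ref{t:main}. Let $\tilde F$ be a finite Galois extension of
$\Q$ containing all the $F_i$.

\medskip\noindent{\bf Step 1}: \emph{There are $p$ and $\chi_0$ such that every
$\psi_i\chi_0$ satisfies Assumption \ref{a:a}.}

\smallskip
Fix $m$ primes, unramified for $\tilde F$ and all $\psi_i$, at which the matrix
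$(a_j(q))$ is invertible. Take a large prime $p$ which splits completely in
$\tilde F$ and in the number field generated by the values of the $\psi_i$, and for
which this matrix is invertible over $\cO$. Choose a prime $r\equiv1\pmod{p-1}$,
unramified for $\tilde F$ and all $\psi_i$, such that $p$ generates
$\F_r^*/\F_r^{*(p-1)}$. This is possible because $X^{p-1}-p$ is irreducible over
$\Q(\mu_{p-1})$.

Conditions (1) and (3) hold for every $\chi_0$ modulo $r$ of order $p-1$, and
$\chi_0(p)$ can be any primitive $(p-1)$th root of unity. Condition (2) fails at
$\fp$ only if the local character of $\Q_p^*$ attached to
$\overline{\psi_i\chi_0}$ is trivial at $p$. This excludes at most
$\sum[F_i:\Q]$ values of $\chi_0(p)$. For large $p$ a suitable $\chi_0$ remains.

\medskip
Put $W_i=\Ind_{F_i}^\Q\overline{\psi_i\chi_0}$, with coefficients in $\F$. Let $G$
be the Galois group over $\Q$ of the field cut out by the $W_i$ over
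$\tilde F(\mu_p)$. It has order prime to $p$. Let $G_1$ be the subgroup fixing
$\mu_p$. As before, inertia at $r$ gives $\tau\in G_1$ acting on every $W_i$ as one
scalar of order $p-1$. For $\alpha\in\Z^m$ put $e_i(\alpha)=\sum_jn_{ij}\alpha_j$.

\medskip\noindent{\bf Step 2}: \emph{If $\alpha\ne0$, then the function
$d_\alpha(\gamma)=\sum_ie_i(\alpha)\dim W_i^{\gamma}$ on $G_1$ is not identically
zero.}

\smallskip
By the choice of $p$, the virtual representations $\sum_in_{ij}\Ind\bar\psi_i$ have
linearly independent traces. So $V=\sum e_i(\alpha)W_i$ is non-zero in the
Grothendieck group of $G$.

On an inertia group at $p$, exactly two characters occur in each simple constituent
of a $W_i$. They are the trivial character and one fixed character of order $p-1$.
Since $p>3$, no such constituent is the twist of another by a non-trivial character
of $G/G_1$. So non-isomorphic constituents have disjoint restrictions to $G_1$, and
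$V|_{G_1}\ne0$.

The Brauer character of $V$ has values in $\Q(\mu_{p-1})$. The element $\tau$ acts
by different scalars on its conjugates under $\Gal(\Q(\mu_{p-1})/\Q)$, so their sum
is a non-zero rational virtual character of $G_1$. By Artin's induction theorem,
this sum contains the trivial character of some cyclic subgroup
$\langle\gamma\rangle$ with non-zero multiplicity. That multiplicity is
$[\Q(\mu_{p-1}):\Q]\,d_\alpha(\gamma)$.

\medskip
Fix a finite set $S_0$ of primes different from $p$. We require that it contain $r$
and the primes ramified for $\tilde F$ or some $\psi_i$, and that it satisfy the
class group condition of Section \ref{s:reg} for every $\psi_i\chi_0$.

\medskip\noindent{\bf Step 3}: \emph{Let $(N_\gamma)_{\gamma\in G_1}$ be
non-negative integers. For all large $n$ there are primes
$q_0,\dots,q_l\equiv1\pmod{p^n}$ outside $S_0$, with $l=\sum N_\gamma+O(1)$, such
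that $\rho_{q_0}$ is non-zero modulo $p$ at each prime of $S_0\cup\{p\}$, and such
that for $S=S_0\cup\{q_0,\dots,q_l\}$ and $\rho=(\rho_{q_0},\dots,\rho_{q_l})$}
\begin{equation}\label{e:orders}
\ord\theta_S(\psi_i\chi_0,\rho)=\sum_{\gamma\in G_1}N_\gamma\dim W_i^\gamma+O(1).
\end{equation}
\emph{The implied constants depend neither on $n$ nor on $(N_\gamma)$.}

\smallskip
By Kummer theory we can choose $q_0\equiv1\pmod{p^n}$ so that no prime of
$S_0\cup\{p\}$ is a $p$th power modulo $q_0$. Consider the total dimension of the
faithful eigenspaces of the kernels $\ker\delta$, for all $i$. It is bounded by
ranks of $S$-unit groups, independently of $n$. Each application of Lemma
\ref{l:dirichlet} lowers one of these eigenspaces, and by Lemma \ref{l:add} and
$(*)$ it raises none. So after $O(1)$ steps all faithful factors $\det_\eta$ are
non-zero.

Next, for each $\gamma$ add $N_\gamma$ primes $q\equiv1\pmod{p^n}$ with Frobenius
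$\gamma$ in $G$ and $\rho_{q_0}(q)\not\equiv0\pmod p$, together with their
characters $\rho_q$. Such primes exist because $|G|$ is prime to $p$. The faithful
factors stay non-zero, again by Lemma \ref{l:add} and $(*)$. The number of places
$v\mid q$ of $F_i$ with $\overline{\psi_i\chi_0}(G_v)=1$ is $\dim W_i^\gamma$. So
Theorem \ref{t:order} gives (\ref{e:orders}).

\medskip
Write $P=\sum_{\alpha\in\mathcal A}c_\alpha X^\alpha$ with $\mathcal A$ finite. Let
$\mathcal Q$ be the set of primes outside $S$ with Frobenius $\tau$ in $G$. Let
$\mathcal M$ be the set of primitive Dirichlet characters of $p$-power order whose
conductor is a product of primes in $\mathcal Q$. The use of such primes to
propagate non-vanishing comes from \cite{fkk,kn}.

\medskip\noindent{\bf Step 4}: \emph{For suitable $(N_\gamma)$ and $n$ the
following holds. For every $\mu\in\mathcal M$ there is a character $\lambda$ of $H$
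such that $\chi=\chi_0\mu\cdot\lambda\rho$ satisfies the conclusion of Theorem
\ref{t:main}.}

\smallskip
Let $S_\mu$ be the union of $S$ and the primes where $\mu$ ramifies. Form
$\theta_{S_\mu}(\psi_i\chi_0,(\rho,\mu))$, and apply the tautological character to
the second group. This gives an element $\theta_i\in\cO[H]$. Modulo $\fm$ that
character is trivial. The Euler factors over $\mathcal Q$ are units, since $\tau$
has no fixed vector on $W_i$. So $\ord\theta_i$ is given by (\ref{e:orders}).

Suppose that $\lambda$ is non-trivial on each of $h_0,\dots,h_l$. Then $\chi$ is
ramified at every $q_j$, and Proposition \ref{p:interp} gives
\begin{equation}\label{e:values}
\lambda(\theta_i)=c_i\,\lambda(\mathcal E_i)\,L(\psi_i\chi,0).
\end{equation}
Here $c_i\ne0$ does not depend on $\lambda$, and $\mathcal E_i\in\cO[H]$ is the
product of the extra factors at $\Sigma_{i,p}$ and the missing Euler factors over
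$S_0$. Each factor has the form $1-ch$ with $c\in\cO^*$ and $h\notin H^p$, so it
has order at most one. Hence $\ord\mathcal E_i=O(1)$.

Fix an integer $e_0>\max|e_i(\alpha)|$, and for $\alpha\in\mathcal A$ put
$$Z_\alpha=x_0\cdots x_l\prod_i\theta_i^{\,e_0+e_i(\alpha)}\,
\mathcal E_i^{\,e_0-e_i(\alpha)} .$$
For fixed $(N_\gamma)$ the sum of the orders of the factors is bounded
independently of $n$ and $\mu$. So for large $n$ the orders add, and
$$\ord Z_\alpha-\ord Z_{\alpha'}=\sum_\gamma N_\gamma\,d_{\alpha-\alpha'}(\gamma)+O(1).$$
By Step 2 we can choose $(N_\gamma)$ so that the sum on the right is non-zero for
all $\alpha\ne\alpha'$ in $\mathcal A$. We multiply this vector by a large integer,
and then take $n$ large. The $Z_\alpha$ now have finite and pairwise different
orders. Their reductions modulo $\fm$ are linearly independent, and hence the
$Z_\alpha$ are linearly independent over $\C$.

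In particular some $\lambda$ does not vanish on
$\sum_\alpha c_\alpha\prod_ic_i^{-e_i(\alpha)}Z_\alpha$. Each $Z_\alpha$ is
divisible by $x_0\cdots x_l\prod\theta_i\mathcal E_i$, so $\lambda$ is non-zero on
all these factors. Thus (\ref{e:values}) applies and every $L(\psi_i\chi,0)$ is
non-zero. The value of $\lambda$ on the sum is a non-zero multiple of
$P(\cL_1(\chi),\dots,\cL_m(\chi))$.

For absolute values, multiply $P$ by its images under all sign changes of the
variables. We may then assume that all exponents in $P$ are even. By the functional
equation, $|L(\psi_i\chi,0)|^2$ is $L(\psi_i\chi,0)^2$ divided by the root number.
Put $Q=q_0\cdots q_l$. For fixed $\mu$, and $\lambda$ as above, the standard
formula for twists of coprime conductor writes the root number as a constant times
$\lambda(h)$ times a power of the Gauss sum of $\lambda\rho$, with $h\in H$
independent of $\lambda$. This Gauss sum is the value of $\lambda$ on
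$\sum_{a\in(\Z/Q)^*}e^{2\pi ia/Q}\rho(a)$. That element has augmentation $\pm1$, so
it is a unit of $\cO[H]$. Passing to absolute values thus multiplies each
$Z_\alpha$ by a non-zero constant and a unit, and the same argument applies.

\medskip\noindent{\bf Step 5}: \emph{The count.}

\smallskip
The conductor of the character $\chi$ in Step 4 is $rQ$ times that of $\mu$, and
different $\mu$ give different $\chi$. For $j\ge1$, the primes $q\in\mathcal Q$ for
which $p^j$ exactly divides $q-1$ have density at least $(p-1)p^{-j}|G|^{-1}$. Each
of them is the conductor of $p^j-1$ characters of $p$-power order. Use only the
primes with $j\le J$. Then the number of characters available at a prime is
bounded, and its mean value over all primes is at least $J/|G|$. By Wirsing's mean
value theorem \cite{wi}, $\mathcal M$ contains at least $X(\log X)^{J/|G|-1-o(1)}$
characters of conductor at most $X$. Since $J$ is arbitrary, Theorem \ref{t:main}
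is proved. \qed

\begin{thebibliography}{BHTY}

\bibitem[Bu]{bu} D. Burns, \emph{Congruences between derivatives of geometric
$L$-functions}, with an appendix by D. Burns, K. F. Lai and K.-S. Tan, Invent.
Math. 184 (2011).

\bibitem[BHTY]{bhty} A. Burungale, W. He, Y. Tian and X. Ye, \emph{Mod $\ell$
non-vanishing of self-dual Hecke $L$-values over CM fields and applications},
arXiv:2508.19706.

\bibitem[Co]{co} P. Colmez, \emph{R\'esidu en $s=1$ des fonctions z\^eta
$p$-adiques}, Invent. Math. 91 (1988).

\bibitem[DS]{ds} S. Dasgupta and M. Spiess, \emph{Partial zeta values, Gross's
tower of fields conjecture, and Gross--Stark units}, J. Eur. Math. Soc. 20 (2018).

\bibitem[DJR]{djr} M. Dimitrov, F. Januszewski and A. Raghuram, \emph{$L$-functions
of $\mathrm{GL}(2n)$: $p$-adic properties and non-vanishing of twists}, Compos.
Math. 156 (2020).

\bibitem[FKK]{fkk} J. Fearnley, H. Kisilevsky and M. Kuwata, \emph{Vanishing and
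non-vanishing Dirichlet twists of $L$-functions of elliptic curves}, J. Lond. Math.
Soc. 86 (2012).

\bibitem[FN]{fn} M. Fischer and A. C. Nordentoft, \emph{Diophantine rank stability
and non-vanishing of $L$-functions}, arXiv:2606.31646.

\bibitem[Gr]{gr} B. H. Gross, \emph{On the values of abelian $L$-functions at
$s=0$}, J. Fac. Sci. Univ. Tokyo 35 (1988).

\bibitem[Hs]{hs} M.-L. Hsieh, \emph{Non-vanishing of Hecke $L$-values modulo $p$},
arXiv:1208.4751.

\bibitem[KS]{ks} G. Kings and J. Sprang, \emph{Eisenstein--Kronecker classes,
integrality of critical values of Hecke $L$-functions and $p$-adic interpolation},
arXiv:1912.03657.

\bibitem[KN]{kn} D. Kriz and A. C. Nordentoft, \emph{Horizontal $p$-adic
$L$-functions}, arXiv:2310.20678.

\bibitem[Lu]{luo} W. Luo, \emph{Nonvanishing of $L$-functions for
$\mathrm{GL}(n,\mathbb A_\Q)$}, Duke Math. J. 128 (2005).

\bibitem[LR]{lr} W. Luo and D. Ramakrishnan, \emph{Determination of modular forms
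by twists of critical $L$-values}, Invent. Math. 130 (1997).

\bibitem[MR]{mr} B. Mazur and K. Rubin, \emph{Kolyvagin systems}, Mem. Amer. Math.
Soc. 168 (2004).

\bibitem[MS]{ms} R. Munshi and J. Sengupta, \emph{Determination of $\mathrm{GL}(3)$
Hecke--Maass forms from twisted central values}, J. Number Theory 148 (2015).

\bibitem[NSW]{nsw} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of
number fields}, 2nd ed., Springer, 2008.

\bibitem[RY]{ry} M. Radziwi{\l}{\l} and L. Yang, \emph{Non-vanishing of twists of
$\mathrm{GL}_4(\mathbb A_\Q)$ $L$-functions}, arXiv:2304.09171.

\bibitem[Ro]{ro} D. E. Rohrlich, \emph{On $L$-functions of elliptic curves and
cyclotomic towers}, Invent. Math. 75 (1984).

\bibitem[ST]{st} P. Schneider and J. Teitelbaum, \emph{Duality for admissible
locally analytic representations}, Represent. Theory 9 (2005).

\bibitem[Tan]{tan} K.-S. Tan, \emph{Generalized Stark formulae over function
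fields}, Trans. Amer. Math. Soc. 361 (2009).

\bibitem[Ta]{ta} J. Tate, \emph{Number theoretic background}, Proc. Sympos. Pure
Math. 33, Part 2 (1979).

\bibitem[Wi]{wi} E. Wirsing, \emph{Das asymptotische Verhalten von Summen \"uber
multiplikative Funktionen}, Math. Ann. 143 (1961).

\bibitem[Yo]{yo} H. Yoshida, \emph{Abelian varieties with complex multiplication
and representations of the Weil groups}, Ann. of Math. 114 (1981).

\end{thebibliography}
\end{document}
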